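\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\kb}{\bar\kappa}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

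\begin{document}

\title[Linearization of finite groups on affine 3-space]{Completions with irreducible boundary and linearization of finite groups on affine 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group of polynomial automorphisms of $\C^3$ is conjugate to a linear group as soon as it has no abelian subgroup of index at most two. In particular, all non-solvable finite subgroups of $\Aut(\A^3)$ are linearizable. The proof starts from a result valid in every dimension: a finite subgroup of $\Aut(\A^n)$ preserves a polynomial fibration, possibly over a point, whose generic fiber has an equivariant log Fano completion with irreducible boundary. In dimension three we analyze these fibrations and completions. We also determine to what extent the linearizing coordinates are unique, which extends the result to forms of $\A^3$ over any field of characteristic zero.
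\end{abstract}

\maketitle

\section*{Introduction}

A subgroup of the group $\Aut(\A^n)$ of polynomial automorphisms of complex affine space is \emph{linearizable} if it is conjugate to a subgroup of $\GL_n(\C)$. The Linearization Problem, raised by Kambayashi \cite{Ka}, asks whether all reductive subgroups have this property. The answer is positive for $n=2$, because $\Aut(\A^2)$ is an amalgamated product. It is negative for $n=4$ by work of Schwarz \cite{Sch}, and there are counterexamples with finite groups \cite{MMP}, including an action of $\mathfrak S_3$ on $\A^4$ \cite{FM}.

In dimension three, semisimple groups were treated by Kraft and Popov \cite{KP}, and the multiplicative group by Kaliman, Koras, Makar-Limanov and Russell \cite{KKMR}. Kraft and Russell \cite{KR} then proved that every \emph{infinite} reductive subgroup of $\Aut(\A^3)$ is linearizable, and left open the case of finite groups. The results we know in that case need a hypothesis on the action: the group fixes a coordinate \cite{KR}, or it consists of tame automorphisms, a theorem of Lamy and Przytycki \cite{LP}. Our main result only makes a hypothesis on the abstract group.

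\begin{theorem}\label{th:main}
Let $G$ be a finite subgroup of $\Aut(\A^3_\C)$ which has no abelian subgroup of index at most $2$. Then $G$ is linearizable.
\end{theorem}

This applies to every non-solvable finite group. It also applies to every group having an irreducible representation of degree $3$, such as $\mathfrak A_4$, $\mathfrak S_4$, the binary polyhedral groups and the Heisenberg group of order $27$. Together with \cite{KR}, it reduces the Linearization Problem in dimension three to finite abelian groups and their extensions of degree two. We prove nothing about these remaining groups, which include the cyclic ones.

\medskip

The strategy comes from the paper \cite{DL} of Dubouloz and Lamy. For a surface with a smooth completion by one rational curve, they showed that an algebraic group of automorphisms either acts biregularly on some completion of this kind, or preserves an $\A^1$-fibration. They also suggested that completions with irreducible boundary, rather than log Mori fiber spaces, could be the appropriate models for the study of $\Aut(\A^3)$. We establish a version of their alternative for finite groups in all dimensions.

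Let $V$ be a smooth affine variety over a field of characteristic zero. A \emph{Fano completion} of $V$ is a normal projective variety $X\supset V$ such that $E=X\sm V$ is an ample $\Q$-Cartier prime divisor, the pair $(X,E)$ is plt, and $-(K_X+E)$ is ample. Closely related notions are the affine Fano varieties of \cite{CDP} and the Koll\'ar compactifications of \cite{Wu}.

\begin{theorem}\label{th:completion}
Let $G$ be a finite subgroup of $\Aut(\A^n_\C)$, $n\geq1$. There exist an integer $0\le r<n$ and algebraically independent $G$-invariant polynomials $f_1,\dots,f_r$ such that the generic fiber of $(f_1,\dots,f_r)\colon\A^n\to\A^r$ has a $G$-equivariant Fano completion.
\end{theorem}

For $n=3$ this leaves three situations. In each of them, the hypothesis of Theorem \ref{th:main} forces all the orbits of $G$ on certain rational curves at infinity to have at least four points, whereas the geometry produces invariant sets of at most three points unless the situation is a standard one.

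The linearizing coordinates turn out to be essentially unique. By descent we obtain:

\begin{maincor}\label{cor:forms}
Let $k$ be a field of characteristic zero and let $V$ be a $k$-variety with $V_{\bar k}\simeq\A^3_{\bar k}$. If $G\subset\Aut_k(V)$ is a finite group with no abelian subgroup of index at most $2$, then $V$ is equivariantly isomorphic to $\A^3_k$ with a linear action of $G$.
\end{maincor}

Section \ref{sec:groups} collects the facts on finite groups that we need, and Section \ref{sec:completion} proves Theorem \ref{th:completion}. The cases $r=2$ and $r=1$ of Theorem \ref{th:main} are treated in Section \ref{sec:fibrations}, and the case $r=0$ in Section \ref{sec:fano}. Section \ref{sec:last} contains the uniqueness statement, the proof of Corollary \ref{cor:forms} and some examples.

\section{Large finite groups and valuations}\label{sec:groups}

We write $R=\cO(\A^3)=\C[x_1,x_2,x_3]$. A finite group $G\subset\Aut(\A^3)$ is linearizable if and only if $R$ is generated by a $G$-stable subspace of dimension $3$. The fixed scheme of an $\ell$-group acting on $\A^3$ is smooth, and it is $\F_\ell$-acyclic by Smith theory \cite[Chapter III]{Br}. So if it has dimension at most one, it is a reduced point or an affine line.

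We call a finite group \emph{large} if it has no abelian subgroup of index at most $2$. We call a finite subgroup of $\PGL_2(\C)$ \emph{polyhedral} if it is isomorphic to $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. All the orbits of a polyhedral group on $\PP^1$ have at least four points. Every other finite subgroup of $\PGL_2(\C)$ has a cyclic subgroup of index at most $2$. Since a central extension of a cyclic group is abelian, a homomorphism from a large group to $\PGL_2(\C)$ with central kernel has polyhedral image.

\begin{lem}\label{lem:val}
Let $G$ be a finite group of $\C$-automorphisms of a field $L$, preserving a valuation $\nu$ trivial on $\C$. Then the kernel of the action of $G$ on the residue field is central. In particular, if $G$ is large and the residue field is $\C(\PP^1)$, then $G$ acts on $\PP^1$ through a polyhedral group.
\end{lem}

\begin{proof}
For $g$ in the kernel, the residue of $g(x)/x$ depends only on $\nu(x)$, and defines a character $\chi_g$ of the value group. The map $g\mapsto\chi_g$ is a homomorphism, so the values of $\chi_g$ are roots of unity and lie in $\C$. It follows that $\chi_{hgh^{-1}}=\chi_g$ for all $h\in G$. The map is also injective, since an element $g\neq1$ has an eigenvector in $L$ with eigenvalue different from $1$. Hence $hgh^{-1}=g$.
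\end{proof}

Composing two divisorial valuations gives the form in which we shall mostly use this lemma.

\begin{cor}\label{cor:four}
Let $G\subset\Aut(\A^3)$ be a large group preserving a divisorial valuation of $\C(\A^3)$. Let $S$ be a normal model of the residue field on which $G$ acts biregularly, and let $\Sigma\subset S$ be a $G$-stable rational curve. Then $G$ acts on the normalization of $\Sigma$ through a polyhedral group. In particular this normalization contains no nonempty $G$-stable set of at most three points.
\end{cor}

\begin{lem}\label{lem:index}
Let $G\subset\Aut(\A^3)$ be large, and let $N$ be a normal subgroup whose index is a power of $2$. Then $N$ is large.
\end{lem}

\begin{proof}
By induction we may assume that the index is $2$. Suppose that $N$ has an abelian subgroup of index at most $2$. Intersecting it with its conjugates, we get an abelian normal subgroup of $G$ whose index divides $8$.

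So $G$ is solvable and not abelian. Let $P$ be a nontrivial Sylow subgroup of the last nontrivial term of its derived series. Then $P$ is normal in $G$ and its elements have Jacobian $1$. Its fixed locus therefore has dimension at most one, and is a point or an affine line. The group $G$ acts on this locus with a fixed point, and the tangent representation there embeds $G$ in $\GL_3(\C)$.

By It\^o's theorem, the degree of an irreducible representation divides the index of any abelian normal subgroup. So this representation is reducible: $G\subset\GL_2\times\GL_1$. The image of $G$ in $\PGL_2$ is then polyhedral, and has an abelian normal subgroup of index a power of $2$. This subgroup contains all the elements of order $3$, which is absurd since they do not commute.
\end{proof}

\section{Equivariant completions with irreducible boundary}\label{sec:completion}

In this section $k$ is a finitely generated extension of $\C$. Varieties over $k$ are integral, but need not be geometrically integral. We denote by $\kb$ the logarithmic Kodaira dimension, and we follow \cite{KM} for the terminology on pairs.

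\subsection{Tools from the log Mori theory}\label{sec:tools}

We use the following results. They are stated over $\C$ in the references, and they apply over $k$ by spreading out.

\smallskip
(A) Let a finite group $G$ act on a projective klt pair $(Y,\Delta)$ on which every $G$-invariant Weil divisor is $\Q$-Cartier. If $K_Y+\Delta$ is not pseudo-effective, some $G$-equivariant $(K_Y+\Delta)$-MMP ends with a $G$-Mori fiber space. This is \cite[Corollary 1.3.3]{BCHM} applied to the quotient pair.

\smallskip
(B) If $U\to T$ is a dominant morphism with $U$ affine, and $F$ is a component of a very general fiber, then $\kb(U)\ge\kb(F)+\kb(T)$ \cite[Corollary 1.6]{Fu2}. We only need $T=\Gm$: if $\kb(U)=-\infty$ and $u$ is a unit on $U$ transcendental over $k$, then the generic fiber of $u$ has $\kb=-\infty$.

\smallskip
(C) A projective dlt pair $(Y,B)$ with $B\neq0$ reduced and $-(K_Y+B)$ ample has a unique minimal lc center. Indeed $H^1(Y,\mathcal I_T)=0$ for every union $T$ of lc centers \cite[Theorem 11.1]{Fu1}. So any two centers meet, and their intersection is a union of centers.

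\subsection{Proof of Theorem \ref{th:completion}}

The theorem follows from the next proposition by induction on the dimension, because the generic fiber in case (a) satisfies the same hypotheses over $k(f)$.

\begin{prop}\label{prop:alternative}
Let $V$ be a smooth affine $k$-variety with $\Pic V=0$ and $\kb(V)=-\infty$, and let $G$ be a finite group of $k$-automorphisms of $V$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a $G$-invariant function $f\in\cO(V)$, transcendental over $k$, whose generic fiber has $\kb=-\infty$;
\item[(b)] $V$ has a $G$-equivariant Fano completion.
\end{enumerate}
\end{prop}

For the rest of the section we assume that (a) fails. By (B), every $G$-invariant unit on $V$ is algebraic over $k$. Moreover
\begin{equation}\label{eq:kappa}
\kb(V\sm S)\ge0\quad\text{for every nonzero $G$-stable reduced divisor $S\subset V$.}
\end{equation}
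To see this, let $f$ be the product of the translates of an equation of $S$, and apply (B) to the unit $f$ on $V\sm S$. The next lemma says that \eqref{eq:kappa} prevents a minimal model program from damaging $V$.

\begin{lem}\label{lem:proper}
Let $Y_0$ be a normal projective $G$-equivariant completion of $V$, with reduced boundary $B_0$. Let $\psi\colon Y_0\dashrightarrow Y$ be an equivariant birational contraction to a $G$-Mori fiber space $Y\to Z$, and put $B=\psi_*B_0$. If $-(K_Y+B)$ is ample over $Z$, then $\dim Z=0$, the divisor $B$ is ample, and $\psi$ induces an isomorphism $V\simeq Y\sm B$.
\end{lem}

\begin{proof}
Suppose that $\psi$ contracts a divisor meeting $V$, or that $\dim Z>0$. In the first case let $S\subset V$ be the union of the contracted divisors. In the second case, choose a $G$-stable ample effective divisor on $Z$ whose preimage has no component in $B$, and let $S\subset V$ be the strict transform of this preimage. In both cases $S\ne0$, and $\psi_*\bar S$ does not meet the generic fiber of $Y\to Z$.

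By \eqref{eq:kappa} there is a nonzero logarithmic pluricanonical form on $V\sm S$. Since $\psi$ extracts no divisor, this form is a section of a positive multiple of $K_Y+B+\psi_*\bar S$. But that divisor is anti-ample on the generic fiber, a contradiction.

So $\dim Z=0$, and the normal varieties $V$ and $Y\sm B$ are isomorphic in codimension one. They have the same regular functions, whence $B\neq0$. As $Y$ has invariant Picard number one, $B$ is ample. Thus $Y\sm B$ is affine, and it is isomorphic to $V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alternative}]
Embed $V$ in a representation of $G$ and resolve its projective closure equivariantly. We get a smooth completion $Y_0$ with simple normal crossing boundary $B_0$. The pull-back $H$ of the hyperplane at infinity is semiample and big, and its support is $B_0$. Writing $B_0=(B_0-\varepsilon H)+\varepsilon H$, we see that $B_0$ is $\Q$-linearly equivalent to a big $G$-invariant klt boundary. Since $\kb(V)=-\infty$, the divisor $K_{Y_0}+B_0$ is not pseudo-effective, by \cite{BCHM}; see also \cite[Proposition 4.1]{Fu2}.

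By (A) and Lemma \ref{lem:proper}, a $(K_{Y_0}+B_0)$-MMP produces an equivariant dlt completion $(Y,B)$ of $V$, of invariant Picard number one, with $B$ and $-(K_Y+B)$ ample.

The components of $B$ form a single $G$-orbit. Indeed two distinct orbits would be numerically proportional, hence proportional up to $\Q$-linear equivalence by the base point free theorem. This would give a unit on $V$ with a nonzero invariant divisor on $Y$. The product of its translates would be an invariant unit transcendental over $k$.

Let $T$ be the minimal lc center given by (C). It is $G$-stable, and its codimension $s$ is the number of components of $B$. If $s=1$ then $(Y,B)$ is plt and we are done.

Assume $s\ge2$. We proceed as in the construction of Koll\'ar components of a singularity \cite{Xu}. Let $E$ be the divisor obtained by blowing up the generic point of $T$. It is an lc place of $(Y,B)$. By \cite[Corollary 1.4.3]{BCHM} there is a birational morphism $\pi\colon Y'\to Y$ with $E$ as its only exceptional divisor and with $-E$ relatively ample. It is unique, hence equivariant. Invariant Weil divisors on $Y'$ are $\Q$-Cartier, and the invariant Picard number of $Y'$ is two. If $B'$ is the strict transform of $B$, then
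\[
K_{Y'}+E+B'=\pi^*(K_Y+B),\qquad B'=\pi^*B-sE.
\]
Put $\Theta=E+(1-\varepsilon)B'$ with $\varepsilon>0$ small and rational. Since $B'$ is $\pi$-ample, $-(K_{Y'}+\Theta)$ is ample. An lc place of $(Y,B)$ other than $E$ is a monomial valuation whose weights $a_1,\dots,a_s\geq0$ are not all equal. Its value on $B'$ is $\sum a_i-s\min a_i>0$. Therefore $(Y',\Theta)$ is plt.

Choose a general $G$-invariant effective $\Gamma\sim_\Q-(K_{Y'}+\Theta)$, so that $(Y',\Theta+\Gamma)$ is still plt. Apply (A) to the klt pair $(Y',\Theta+\Gamma-\frac12E)$, whose log canonical class is $-\frac12E$. We get an equivariant birational contraction $Y'\dashrightarrow X$ to a $G$-Mori fiber space $X\to Z$. The divisor $E$ is positive on each contracted ray, so it is not contracted.

The divisor $-(K_{Y'}+E+B')$ is big. Its push-forward to $X$ is big as well, hence ample over $Z$. By Lemma \ref{lem:proper}, $X$ is a completion of $V$ of invariant Picard number one. So exactly one orbit of divisors was contracted, and it can only be $B'$. Thus $X\sm V=E$, and both $E$ and $-(K_X+E)$ are ample. Finally $K_{Y'}+\Theta+\Gamma\sim_\Q0$, so $(X,E+\Gamma_X)$ has the same discrepancies as $(Y',\Theta+\Gamma)$. Hence $(X,E)$ is plt.
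\end{proof}

\section{Large groups preserving a fibration}\label{sec:fibrations}

In this section and the next one, $G\subset\Aut(\A^3)$ is a large group and $r$ is an integer given by Theorem \ref{th:completion}.

\subsection{Fibrations by curves}\label{sec:curves}

\begin{prop}\label{prop:r2}
If $r=2$, then $G$ is linearizable.
\end{prop}

We refer to \cite{Fr} for the basic properties of locally nilpotent derivations. We also use two theorems about a nonzero locally nilpotent derivation $D$ of $R$ with kernel $A$. The ring $A$ is a polynomial ring in two variables (Miyanishi \cite{Mi2}), and the \emph{plinth ideal} $A\cap D(R)$ is a principal ideal of $A$ (Bonnet, Daigle and Kaliman; see \cite[Theorem 1]{DK}).

Let $K$ be the algebraic closure of $\C(f_1,f_2)$ in $\C(\A^3)$. The generic fiber is a smooth affine curve with $\kb=-\infty$ and field of constants $K$, so it is $\Spec K[t]$. A multiple of $\partial/\partial t$ by an element of $\C[f_1,f_2]$ is a locally nilpotent derivation of $R$. Its kernel $A=R\cap K$ is $G$-stable and has fraction field $K$. By Miyanishi's theorem and linearization in the plane, $A=\C[p,q]$ with $\C p\oplus\C q$ stable under $G$.

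After multiplying $t$ by an element of $K^*$ we may assume that
\[
\omega:=dx_1\wedge dx_2\wedge dx_3=dp\wedge dq\wedge dt .
\]
Then $D=\partial/\partial t$ satisfies $dp\wedge dq\wedge dP=D(P)\,\omega$. So $D$ preserves $R$, and $G$ preserves $\C D$. Let $F$ generate the plinth ideal of $D$, and choose $z\in R$ with $D(z)=F$. After adding an element of $K$ to $t$, we have $z=Ft$ and $R[F^{-1}]=A[F^{-1}][t]$. Let $F_0$ be the product of the distinct prime factors of $F$. It is a semi-invariant of $G$.

\begin{lem}\label{lem:leading}
If $P\in R$ has degree $n$ in $t$ and leading coefficient $c$, then $c\in A$ and $F_0^n$ divides $c^2$.
\end{lem}

\begin{proof}
We have $n!\,c=D^n(P)\in A$. Let $h$ be a prime factor of $F$ in $A$. Since $A$ is factorially closed in $R$, the element $h$ is prime in $R$, and the surface $S=\{h=0\}\subset\A^3$ dominates the curve $\Gamma=\{h=0\}\subset\Spec A$.

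The restriction of $z$ to $S$ does not belong to $\C(\Gamma)$. Otherwise we could write $az-b=hz'$ with $a,b\in A$, $h\nmid a$ and $z'\in R$. Then $D(z')=aF/h$ would lie in the plinth ideal, which is false.

The morphism $\A^3\to\Spec A$ is smooth at a general point of $S$. So over a general point $y\in\Gamma$ there are two points of $S$ at which this morphism is smooth and $z$ takes different values. Take an arc $\gamma\colon A\to\C[[u]]$ transversal to $\Gamma$ at $y$, and lift it to arcs $\gamma_1,\gamma_2\colon R\to\C[[u]]$ through these two points. Put $t_i=\gamma_i(z)/\gamma(F)$. Then $\ord(t_1-t_2)\le-1$. Since $y$ is general, $\ord\gamma(c)$ is the multiplicity of $h$ in $c$.

Apply $\gamma$ to the coefficients of $P$, and factor the result as $P^\gamma=\gamma(c)\prod_{j=1}^n(t-\alpha_j)$ over an algebraic closure of $\C((u))$. By Taylor's formula, the polynomial $P^\gamma(t_i+s)=\sum_m\gamma_i(D^mP)s^m/m!$ has coefficients in $\C[[u]]$. Gauss's lemma gives
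\[
\ord\gamma(c)+\sum_{j=1}^n\min\{0,\ord(t_i-\alpha_j)\}\ge0\qquad(i=1,2).
\]
For each $j$, one of $\ord(t_1-\alpha_j)$ and $\ord(t_2-\alpha_j)$ is at most $-1$. Adding the two inequalities, we get $2\ord\gamma(c)\ge n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:r2}]
If $F$ is constant, then $R=A[t]$. The space $A\oplus\C t=D^{-1}(\C)$ is $G$-stable, so it contains a $G$-stable line complementary to $A$, and $G$ is linearizable. We assume that $F$ is not constant and derive a contradiction.

If $P\in K[t]$ has leading term $ct^n$, we give it the bidegree $(n,\deg c)$, where $\deg p=\deg q=1$. We put $\hat P=\hat ct^n$, where $\hat c$ is the leading form of $c$. With the lexicographic order, the bidegree defines a $G$-invariant valuation with residue field $\C(p/q)$. By Lemma \ref{lem:val}, $G$ acts on $\Proj A$ through a polyhedral group. So the nonconstant semi-invariant form $\hat F_0$ is divisible by a product $\Phi=\ell_1\ell_2\ell_3\ell_4$ of four pairwise independent linear forms.

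Let $\hat R\subset\C[p,q,t]$ be the bigraded algebra spanned by the $\hat P$ with $P\in R$. It contains $p$, $q$ and $\hat Ft$. By Lemma \ref{lem:leading},
\begin{equation}\label{eq:div}
\Phi^n \text{ divides } c^2\quad\text{for every bihomogeneous element } ct^n\in\hat R .
\end{equation}

We now take the leading part of a second derivation, following the method of Makar-Limanov \cite{ML}. Choose $D'$ among the $\partial/\partial x_i$ with $D'(p)\ne0$, and write $D'=\alpha\partial_p+\beta\partial_q+\gamma\partial_t$ with $\alpha,\beta,\gamma\in K[t]$. Let $(e,d)$ be the largest of the bidegrees of $\alpha/p$, $\beta/q$ and $\gamma/t$. Then $e\ge0$ because $\alpha\neq0$. Let $\hat D\neq0$ be the part of $D'$ of bidegree $(e,d)$. For $P\in R$, the element $\hat D(\hat P)$ is either zero or the leading form of $D'(P)$. So $\hat D$ is a locally nilpotent derivation of $\hat R$. Since $D'$ preserves $\omega$, we have $\partial_p\alpha+\partial_q\beta+\partial_t\gamma=0$. Taking the part of bidegree $(e,d)$ shows that $\hat D$ preserves $\omega$ too.

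Let $L$ be the fraction field of $\ker\hat D$. It has transcendence degree two, and there is an element $s$ with $\hat R\subset L[s]$, $L(s)=\C(p,q,t)$ and $\hat D=\partial/\partial s$. Let $\delta$ be the degree in $s$. It is nonnegative on $\hat R\sm\{0\}$.

The kernel of $\hat D$ is not contained in $\C[p,q]$. Otherwise we would have $\hat D=bt^{e+1}\partial_t$ with $b\in K^*$, and no power of this derivation kills $\hat Ft$. So the kernel contains a nonzero bihomogeneous element $ct^n$ with $n\ge1$. From $\delta(ct^n)=0$ and \eqref{eq:div} we get
\begin{equation}\label{eq:upper}
\delta(\Phi)+2\delta(t)\le0 .
\end{equation}

On the other hand, $\omega$ is invariant under $\hat D$, so $\omega=\eta\wedge ds$ for a $2$-form $\eta$ on $L$. Thus $\omega$ has a double pole along the divisor $s=\infty$. For $i\neq j$, the form $\omega/(\ell_i\ell_jt)$ is a constant multiple of $\frac{d\ell_i}{\ell_i}\wedge\frac{d\ell_j}{\ell_j}\wedge\frac{dt}t$, so it has at most a simple pole there. Hence $\delta(\ell_i\ell_jt)\ge1$. Adding these inequalities for the pairs $(1,2)$ and $(3,4)$ gives $\delta(\Phi)+2\delta(t)\ge2$, which contradicts \eqref{eq:upper}.
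\end{proof}

\subsection{Fibrations by surfaces}

\begin{prop}\label{prop:r1}
If $r=1$, then $G$ is linearizable.
\end{prop}

Let $K$ be the algebraic closure of $\C(f_1)$ in $\C(\A^3)$ and let $A=R\cap K$. This normal ring embeds in the coordinate ring of a general line of $\A^3$, so $A=\C[f]$ for some polynomial $f$, and $K=\C(f)$. After adding a constant to $f$ we may assume that it is a semi-invariant. Let $(X,E)$ be the equivariant Fano completion of the generic fiber $V_K=\Spec(R\otimes_AK)$. It is a geometrically integral $K$-surface on which $G$ acts semilinearly.

Since $E$ is irreducible, the units of $V_K$ lie in $K$. Every factor of $f-c$, $c\in\C$, is such a unit and so lies in $A$. Hence all the fibers $S_c=\{f=c\}$ are irreducible and reduced.

\begin{lem}\label{lem:generic}
The linear system $|E|$ identifies $(X,E)$ either with $\PP^2_K$ and a line, or with a smooth quadric in $\PP^3_K$ and a smooth plane section. In the second case the two rulings are conjugate over $K$. Moreover, the Sylow $2$-subgroups of $G'=[G,G]$ are not cyclic.
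\end{lem}

\begin{proof}
The curve $E$ is smooth because $(X,E)$ is plt, and geometrically connected because it is ample. Each singular point of $X_{\bar K}$ lies on $E$ and contributes at least $\frac12$ to the different. Since $(K_X+E)\cdot E<0$, the curve $E$ has genus zero and $X_{\bar K}$ has at most three singular points.

Let $S$ be a smooth projective equivariant model over $\C$ of the field $K(E)$, on which $f$ defines a $\PP^1$-fibration. The fiber over $\infty$ is a $G$-stable tree of rational curves. After blowing up a node if necessary, it has a $G$-stable component $\Sigma$. By Corollary \ref{cor:four}, $G$ has a polyhedral quotient. The derived group of that quotient contains a Klein four-group, which proves the last assertion.

If $X$ were singular, its singular locus would define a $G$-stable multisection of $S\to\PP^1$ of degree at most three. Intersecting it with the fiber over $\infty$ and retracting that tree onto $\Sigma$, we would get a nonempty stable set of at most three points of $\Sigma$. So $X$ is smooth.

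Since $\Pic V_K=0$, we have $\Pic X=\Z E$. Write $-K_X=(a+1)E$ with $a\ge1$. Adjunction gives $aE^2=2$. So $X_{\bar K}$ is a del Pezzo surface of degree $9$, or of degree $8$ and index $2$, and $E$ is as stated. In the second case the rulings are conjugate because $\Pic X$ has rank one.
\end{proof}

\begin{lem}\label{lem:b1}
For every $c\in\C$, the smooth locus $\tilde S_c^\circ$ of the normalization $\tilde S_c$ of $S_c$ has first Betti number zero.
\end{lem}

\begin{proof}
We use rational coefficients. Choose a finite set $\Lambda\ni c$ such that $f$ is a locally trivial fibration over $U=\A^1\sm\Lambda$. The fiber is a plane or a smooth affine quadric. So its $H_1$ vanishes, and its $H_2$ is zero or spanned by the difference of the two rulings. In the second case some monodromy acts on $H_2$ by $-1$, by Lemma \ref{lem:generic}. Since $U$ has the homotopy type of a graph, we get $H_2(f^{-1}U)=0$. The exact sequence
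\[
0=H^3_c(\A^3)\to H^3_c(f^{-1}\Lambda)\to H^4_c(f^{-1}U)\simeq H_2(f^{-1}U)
\]
gives $H^3_c(S_c)=0$. The normalization map is an isomorphism outside a curve, so $H^3_c(S_c)\to H^3_c(\tilde S_c)$ is onto. As $\tilde S_c$ has finitely many singular points, $H_1(\tilde S^\circ_c)\simeq H^3_c(\tilde S_c^\circ)\simeq H^3_c(\tilde S_c)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:r1}]
Consider the $G$-stable $A$-module $M=R\cap H^0(X,E)$, of rank $3$ or $4$. Filter it by $d(h)=\max_{g\in G}\deg g(h)$. Since $f$ is a semi-invariant, $d(fh)=\deg f+d(h)$. So $\gr M$ is a torsion-free, hence free, graded $\C[f]$-module, whose part of degree zero is $\C$. Choose a $G$-stable graded complement of $f\gr M$ and lift it equivariantly to $M$. We obtain a $G$-stable complex vector space $W\subset R$, of dimension $2$ or $3$, with
\[
M=A\otimes_\C(\C\oplus W).
\]
The group $G'$ fixes $f$, so it acts faithfully on $W$. Since $M\cap(f-c)R=(f-c)M$, the space $\C\oplus W$ injects into $\cO(S_c)$ for every $c$.

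Let $T_c$ be the closure of the image of $S_c\to W^*$. It is irreducible, $G'$-stable and contained in no affine hyperplane, so $G'$ acts faithfully on it. If $T_c$ were a curve, its normalization would be dominated by $\tilde S_c^\circ$, and would be $\A^1$ by Lemma \ref{lem:b1}. This is impossible because $G'$ is not cyclic. (Kraft and Russell make a similar observation for families of planes in \cite[\S3]{KR}.) So $T_c$ is a surface.

The subalgebra $R'=A[W]$ of $R$ satisfies $R'\otimes_AK=R\otimes_AK$. It is either $A[x,y]$, or $A[x,y,z]/(Q)$ for a primitive polynomial $Q$ of degree two over $A$. In the second case $T_c$ is a surface other than a plane on which the reduction of $Q$ modulo $f-c$ vanishes, so this reduction is an irreducible equation of $T_c$. In both cases $R'/(f-c)\to R/(f-c)$ is injective for every $c$. Hence $R'=R$. If $\dim W=2$, the space $\C f\oplus W$ linearizes $G$.

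Assume $\dim W=3$. The group $G'\subset\SL(W)$ multiplies $Q$ by a character. Its cube is trivial, because the quadratic part of $Q$ is nondegenerate. So a Sylow $2$-subgroup of $G'$ fixes $Q$ and embeds in $\SO_3(\bar K)$. As it is not cyclic, it contains a Klein four-group. In a basis $x,y,z$ of $W$ diagonalizing this group,
\[
Q=\alpha x^2+\beta y^2+\gamma z^2-\delta,\qquad \alpha,\beta,\gamma,\delta\in\C[f]\sm\{0\}.
\]
The fixed scheme of the involution $(x,y,z)\mapsto(x,-y,-z)$ is the curve $\Spec\C[f,x]/(\alpha x^2-\delta)$, which must be an affine line. On this line $f$ is a polynomial of degree two, so it is a finite map with one branch point.

Finiteness implies that $\alpha$ divides $\delta$, and then $\alpha$ is constant because $\alpha x^2-\delta$ is irreducible. The roots of $\delta$ are the branch points, and they are simple because the curve is smooth. So $\deg\delta=1$. In the same way $\beta$ and $\gamma$ are constant. Therefore $f\in\C[x,y,z]$, and $W$ generates $R$.
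\end{proof}

\section{Large groups acting on a Fano completion}\label{sec:fano}

It remains to treat the case $r=0$.

\begin{prop}\label{prop:r0}
If the action of $G$ extends to a Fano completion $(X,E)$ of $\A^3$, then $G$ is linearizable.
\end{prop}

We first attach to $(X,E)$ a cone $C$ over $E$ which is a degeneration of $\A^3$. We then determine $E$ and $C$, and finally lift the equation of $C$.

\subsection{The cone at infinity}

Put $R_m=H^0(X,mE)\subset R$ and
\[
\mathcal R=\bigoplus_{m\ge0}R_mt^m,\qquad A=\mathcal R/t\mathcal R=\bigoplus_{m\geq 0} R_m/R_{m-1},\qquad \cX=\Spec\mathcal R,\qquad C=\Spec A .
\]
The ring $A$ is a finitely generated graded domain with $\Proj A=E$. The groups $\Gm$ and $G$ each act faithfully on it. We denote the vertex of $C$ by $0$.

\begin{lem}\label{lem:cone}
The variety $C$ is normal and klt, $K_C$ is Cartier, and $C\sm\{0\}$ is simply connected. The surface $E$ has second Betti number one.
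\end{lem}

\begin{proof}
We have $\Cl X=\Z E$, so $K_X+E\sim-aE$ with $a>0$. If $NE$ is Cartier, the affine cone over the pair $(X,E)$ with respect to $NE$ is therefore plt \cite[\S3.1]{Ko2}. The variety $\cX$ is a finite cover of this cone, \'etale in codimension one, so $(\cX,C)$ is plt \cite[Proposition 5.20]{KM}. The ring $\mathcal R$ is factorial, because $t$ is prime and $\mathcal R[t^{-1}]=R[t^{\pm1}]$. By adjunction, $C$ is normal and klt and $K_C$ is Cartier.

The fundamental group of $\cX\sm C\simeq\A^3\times\Gm$ is generated by a small loop around $C$. Since $\cX$ is normal, it follows that $\cX\sm\{0\}$ is simply connected. We now apply the local Lefschetz theorem of Hamm (\cite{Ha}; see also \cite[Part II, \S1.3]{GM}): if $C$ is defined by one equation in a germ $\cX$, and $\cX\sm C$ is smooth of dimension $n$, then the pair formed by their links is $(n-2)$-connected. Here $n=4$, and the punctured cones retract onto their links. So $C\sm\{0\}$ is simply connected.

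Finally $H^i_c(\A^3)=0$ for $i<6$, so $H^2(E,\Q)\simeq H^2(X,\Q)$. Since $X$ is a klt Fano variety, $H^1(\cO_X)=H^2(\cO_X)=0$. Hence $H^2(X,\Q)=\Pic(X)_\Q=\Q$.
\end{proof}

By \cite{De}, $A=\bigoplus_mH^0(E,\lfloor mL\rfloor)$ for an ample $\Q$-divisor $L$ on $E$. Let $\Delta_i$ be the curves along which $L$ is not integral, let $m_i\ge2$ be the corresponding denominators, and put $\Delta=\sum(1-\frac1{m_i})\Delta_i$. The integer $m_i$ is the order of the generic isotropy group of $\Gm$ over $\Delta_i$, so $\Delta$ is $G$-invariant. Since $C$ is klt, the pair $(E,\Delta)$ is klt and $-(K_E+\Delta)$ is ample \cite{Ko1}. In particular $E$ is a rational surface of Picard number one with quotient singularities. Corollary \ref{cor:four} applies to $E$ and to its equivariant blow-ups.

\subsection{The boundary surface}

The construction of the cylinder in the next proof is that of Kishimoto, Prokhorov and Zaidenberg \cite{KPZ}.

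\begin{lem}\label{lem:pencil}
There are a point $p\in E$ and a surjective morphism $\varphi\colon E\sm\{p\}\to\PP^1$ with the following properties.
\begin{enumerate}
\item The support of each fiber is an affine line whose closure contains $p$. It contains at most one singular point of $E$. Such a point is a cyclic quotient singularity, and the fiber through it is multiple.
\item At most one component of $\Delta$ is horizontal, and $\varphi$ restricts to an open immersion on it.
\item Every connected normal finite cover of $E$ which is \'etale in codimension one has a single point over $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The derivation $\partial/\partial x_1$ induces a nonzero homogeneous locally nilpotent derivation of $A$. Let $B$ be its kernel and $e$ the greatest common divisor of the degrees occurring in $B$. For a suitable homogeneous $b\in B$ of positive degree we have $A_b=B_b[s]$ and $B_b=B'[u^{\pm1}]$, where $s$ and $u$ are homogeneous, $\deg u=e$, and $B'$ has degree zero. The degree of $s$ is prime to $e$. So $E$ contains the cylinder
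\[
U=\Spec B'[s^eu^{-\deg s}]=Z\times\A^1,
\]
where $Z=\Spec B'$ is a smooth rational curve. The group $\Gm$ acts freely where $bs\neq0$, so $\Delta\cap U\subset Z\times\{0\}$.

The projection to $Z$ defines a rational map $\varphi\colon E\dashrightarrow\PP^1$. It is not a morphism, since $E$ has Picard number one. Its general fiber has one place at infinity. So it has exactly one base point $p$, and the curves in $E\sm U$ are vertical. This gives (2).

Take a resolution $\hat E$ of $E$ on which $\varphi$ becomes a $\PP^1$-fibration. Exactly one exceptional curve is horizontal. Each fiber contains a non-exceptional curve, because the exceptional locus is negative definite. The Picard number of $\hat E$ is one more than the number of exceptional curves. It also equals $2+\sum(n_F-1)$, where $n_F$ is the number of components of the fiber $F$. So each fiber contains exactly one non-exceptional curve.

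Thus the fibers of $\varphi$ are irreducible. Their closures are ample, so they contain $p$ and have affine complements. By Miyanishi's theorem on $\A^1$-fibrations of normal affine surfaces \cite{Mi1}, each reduced fiber is an affine line containing at most one singular point, which is a cyclic quotient singularity. A fiber of multiplicity one is a smooth Cartier divisor, so $E$ is smooth along it. This proves (1).

For (3), the cover is \'etale over $U$, so the preimage of $U$ is a cylinder $Z'\times\A^1$ with $Z'$ irreducible. Its general line has one point at infinity. This point lies in the finite preimage of $p$, so it does not depend on the line. By going-down, every point over $p$ lies on the closure of a general line. So there is only one such point.
\end{proof}

We write $\PP(1,1,n)$, $n\ge1$, for the weighted projective plane, including $\PP^2$.

\begin{lem}\label{lem:surface}
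Either $E\simeq\PP(1,1,n)$, or $E\simeq\PP^2/\mu_n$ with $n\geq2$, where $\mu_n$ acts diagonally and freely outside the three coordinate points, and $G$ permutes the three singular points transitively.
\end{lem}

\begin{proof}
If $p$ were a non-cyclic quotient singularity, it would be the only one. The central curve of its minimal resolution would then be $G$-stable, with three marked points, contrary to Corollary \ref{cor:four}. So the local fundamental group at $p$ is cyclic. By Lemma \ref{lem:pencil}(3), every connected Galois cover of $E$ which is \'etale in codimension one is cyclic.

Suppose that $\varphi$ has three multiple fibers. The corresponding triangle group has a non-cyclic finite quotient. This defines a Galois cover of $\PP^1$ whose ramification indices divide the multiplicities. Its normalized pull-back to $E$ is connected, non-cyclic and \'etale in codimension one, a contradiction. So there are at most two multiple fibers. Hence $E$ has at most three singular points, all cyclic, and if there are three then $p$ is one of them.

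Let $\tilde E$ be the minimal resolution. Its exceptional locus consists of at most three chains. Assume first that $G$ does not permute three of them transitively. Then $G$ acts on the set of exceptional curves through a $2$-group, and the kernel $N$ is large by Lemma \ref{lem:index}. The group $N$ acts trivially on $\Pic\tilde E$, so it preserves every negative curve. If $\tilde E$ had Picard number at least three, it would have a $\PP^1$-fibration with a reducible fiber. Two adjacent components of that fiber would meet in a fixed point of $N$, contrary to Corollary \ref{cor:four}. So $\tilde E$ is $\PP^2$ or a Hirzebruch surface, and $E\simeq\PP(1,1,n)$.

Assume now that $G$ permutes three singular points transitively, and let $n$ be the order of their local groups. Let $\Lambda\subset\Pic\tilde E$ be spanned by the exceptional curves, and let $\bar\Lambda$ be its saturation. The group $\Lambda^*/\Lambda\simeq(\Z/n)^3$ has a filtration with quotients
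\[
\bar\Lambda/\Lambda,\qquad\bar\Lambda^*/\bar\Lambda,\qquad\Lambda^*/\bar\Lambda^* .
\]
The first is the torsion of $\Cl E$, which is cyclic by the first paragraph. The third is dual to the first. The second is cyclic because $\bar\Lambda$ is primitive of corank one in a unimodular lattice. All three are killed by $n$, so all three have order $n$.

Hence there is a connected cyclic cover $E'\to E$ of degree $n$, \'etale in codimension one. Lemma \ref{lem:pencil}(3) holds at $p$ and at its translates by $G$, so $E'$ has one point over each singular point. Therefore $E'$ is smooth. It is a del Pezzo surface with Euler characteristic $n(\chi(E)-3)+3=3$, that is, $E'\simeq\PP^2$.
\end{proof}

\begin{lem}\label{lem:pair}
Either $E$ is toric and $\Delta$ is supported on its toric boundary, or $E=\PP^2$ and the support of $\Delta$ is a smooth conic.
\end{lem}

\begin{proof}
We first show that no fixed point of $G$ lies on $\Delta$. By Lemma \ref{lem:surface}, a fixed point is smooth or is the vertex of $\PP(1,1,n)$. Blow it up, and let $\Sigma$ be the exceptional curve and $\tilde\Delta$ the strict transform of $\Delta$. The log discrepancy of $\Sigma$ is positive, so $(K+\tilde\Delta+\Sigma)\cdot\Sigma<0$, that is, $\tilde\Delta\cdot\Sigma<2$. The coefficients of $\Delta$ are at least $\frac12$, so $\tilde\Delta$ meets $\Sigma$ in at most three points. By Corollary \ref{cor:four} it does not meet $\Sigma$.

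By Lemma \ref{lem:pencil}, only $p$ can lie on three components of $\Delta$, and in that case it would be fixed. So no point lies on three components. In particular $\Delta$ has at most two vertical components, and at most three components in all. If $\Delta=0$ we are done.

Suppose that $\Delta$ has one component $\Delta_1$. It is rational and smooth away from $p$. It is also smooth at $p$, as a unique singular point would be fixed. By Corollary \ref{cor:four}, it contains no singular point of $E$. This excludes $E=\PP^2/\mu_n$, because the preimage of $\Delta_1$ in $\PP^2$ would be a connected \'etale cover of $\PP^1$ of degree $n$. So $E=\PP(1,1,n)$, and $\Delta_1$ has weighted degree $kn$ for some $k$. Adjunction gives $k(n+2-kn)=2$. Either $k=1$, and $\Delta_1$ is toric in suitable coordinates, or $k=2$ and $n=1$.

Suppose finally that $\Delta$ is reducible, and let $\Delta_1$ be a vertical component. The other components cut out one or two points on its normalization. So its stabilizer is not large, and has index $3$ by Lemma \ref{lem:index}. Thus $\Delta$ has three components, permuted transitively. Two of them are vertical, and the third is a section of $\varphi$ not passing through $p$. They meet pairwise in three distinct points.

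If $E$ were $\PP(1,1,n)$ with $n\ge2$, the rulings through these three points would contradict Corollary \ref{cor:four} on the exceptional curve over the vertex. So $E=\PP^2/\mu_n$ with $n\ge1$. The preimages of the three components in $\PP^2$ have the same degree $d$, and $\frac32d<3$ because $-(K_E+\Delta)$ is ample. So they are three non-concurrent $\mu_n$-stable lines, and the pair is toric.
\end{proof}

\subsection{The equation of the cone}

\begin{lem}\label{lem:equation}
The algebra $A$ has one of the following presentations, with homogeneous generators.
\begin{enumerate}
\item[(i)] $A=\C[x,y,z]$, and $\langle x,y,z\rangle$ is $G$-stable.
\item[(ii)] $A=\C[x,y,z,w]/(Q(x,y,z)-\varepsilon w^m)$, where $Q$ is a nondegenerate quadratic form and $\varepsilon\in\{0,1\}$. The line $\C w$ is $G$-stable, and $\langle x,y,z\rangle$ is an irreducible $G$-module.
\item[(iii)] $A=\C[x,y,z,w]/(xyz-w^m)$ with $m\ge2$. The line $\C w$ is $G$-stable, and $G$ permutes the lines $\C x$, $\C y$, $\C z$ transitively.
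\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $E=\PP^2$ and that $\Delta$ is supported on the conic $\Delta_1=\{Q=0\}$. Up to a principal divisor, $L=kH+\frac bm\Delta_1$, where $H$ is a line, $m\geq2$ and $\gcd(b,m)=1$. Grade $\hat A=\C[x,y,z,w]/(Q-w^m)$ by $\Lambda=\Z^2/\Z(-2,m)$, giving $x,y,z$ the degree $(1,0)$ and $w$ the degree $(0,1)$. The piece of degree $(i,j)$ is $H^0(\PP^2,\lfloor iH+\frac jm\Delta_1\rfloor)$.

Hence $A=\hat A^\Pi$, where $\Pi$ is dual to the finite group $\Lambda/\Z(k,b)$. Since $\gcd(b,m)=1$, the group $\Pi$ acts freely on $\Spec\hat A\sm\{0\}$. So $\Pi$ is trivial by Lemma \ref{lem:cone}. The spaces $\langle x,y,z\rangle$ and $\C w$ are then graded pieces of $A$, so they are $G$-stable. The first is irreducible, because $G$ acts on the conic through a polyhedral group. We are in case (ii).

Otherwise, by Lemma \ref{lem:pair}, $C$ is a simplicial affine toric variety. So $C=\A^3/\Pi$ for a finite diagonal group $\Pi$ without reflections, and $\Pi\subset\SL_3$ because $K_C$ is Cartier. Let $\Pi_0$ be generated by the elements of $\Pi$ that fix a nonzero vector. Then $\Pi/\Pi_0$ acts freely on $(\A^3\sm\{0\})/\Pi_0$, so $\Pi=\Pi_0$ by Lemma \ref{lem:cone}.

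This $\A^3$ is the normalization of $C$ in the universal cover of its smooth locus. So the lifts of the elements of $G$ form a finite extension $\tilde G$ of $G$ by $\Pi$, which is again large. The grading lifts uniquely to a positive rational grading, which is preserved by $\tilde G$. Choose a graded $\tilde G$-stable complement to the square of the ideal of the origin. We obtain homogeneous coordinates $u_1,u_2,u_3$ in which $\tilde G$ is linear and $\Pi$ is diagonal. If $\Pi$ is trivial we are in case (i). Assume that it is not.

Suppose that two of the three characters of $\Pi$ coincide. Then the elements of $\Pi$ have the form $\mathrm{diag}(\zeta,\zeta,\zeta^{-2})$, and $\Pi=\Pi_0$ is generated by $\mathrm{diag}(-1,-1,1)$. So $\tilde G\subset\GL_2\times\GL_1$, and its image in $\PGL_2$ is polyhedral. The module $\langle u_1^2,u_1u_2,u_2^2\rangle$ is then irreducible, and we are in case (ii) with $\varepsilon=0$ and $w=u_3$.

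Suppose that the three characters are distinct. Then $\tilde G$ permutes the lines $\C u_i$ with abelian kernel. As it is large, it permutes them transitively. So the pointwise stabilizers in $\Pi$ of the three axes have the same order $m$. They generate the group of all diagonal matrices of determinant one with entries in $\mu_m$. The invariants of this group are generated by $u_1^m,u_2^m,u_3^m$ and $u_1u_2u_3$, and we are in case (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:r0}]
Lift the generators of Lemma \ref{lem:equation} equivariantly to elements of $R$ of the same degrees, and keep the same names. These lifts generate $R$, so case (i) is settled. In the other cases they embed $\A^3$ in $\A^4$ as a hypersurface $\{\Theta=0\}$. The polynomial $\Theta$ is a semi-invariant, and its leading form for the weighted degree is the equation of $C$.

In case (ii) the generators $x,y,z$ have the same degree, so
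\[
\Theta=Q(x,y,z)+\sum_jw^j\lambda_j(x,y,z)-P(w)
\]
with linear forms $\lambda_j$. Each $\lambda_j$ is a semi-invariant, hence zero by irreducibility. The hypersurface $Q=P(w)$ is smooth, so $P$ is nonzero with simple roots. Its fibers over the $w$-line are smooth affine quadrics, of Euler characteristic $2$, except for $\deg P$ cones, of Euler characteristic $1$. So
\[
1=\chi(\A^3)=2(1-\deg P)+\deg P,
\]
and $\deg P=1$. Thus $R=\C[x,y,z]$ and $G$ is linearizable.

We show that case (iii) does not occur. The kernel $N$ of $G\to\mathfrak S_3$ acts diagonally on $x,y,z,w$. It is not central, for otherwise the preimage of $\mathfrak A_3$ would be abelian of index at most $2$. Let $P$ be a nontrivial Sylow subgroup of the abelian group $[G,N]$. It is normal in $G$ and it fixes $w$. It acts nontrivially on one of $x,y,z$, hence on all three by transitivity. So its fixed scheme in $\A^3$ is $\Spec\C[w]/(\Theta(0,0,0,w))$, which has length $m\ge2$. But this scheme must be a reduced point.
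\end{proof}

Theorem \ref{th:main} follows from Theorem \ref{th:completion} and Propositions \ref{prop:r2}, \ref{prop:r1} and \ref{prop:r0}.

\section{Uniqueness, forms and examples}\label{sec:last}

\subsection{Uniqueness of the linearizing coordinates}

Call a \emph{frame} a $G$-stable subspace of dimension $3$ which generates $R$. A large group is not abelian, so a frame is either irreducible, or the sum of an irreducible plane and a line.

\begin{prop}\label{prop:unique}
Let $G\subset\Aut(\A^3)$ be large. If some frame is irreducible, it is the only frame. Otherwise all frames contain the same irreducible plane.
\end{prop}

\begin{proof}
Let $W$ and $W'$ be two frames, and measure degrees with respect to $W$.

Suppose that $W$ is irreducible. Then $G$ has a unique fixed point, and both frames are isomorphic to the cotangent space there. So $W'$ is irreducible. Its nonzero elements therefore have the same degree $d$, and their leading forms span a copy of $W'$. If $d=1$ then $W'=W$.

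If $d>1$, the leading forms are algebraically dependent, because the Jacobian of a basis of $W'$ is constant. So they define an equivariant dominant rational map from $\PP^2$ to a rational plane curve $T$ which is not a line. The induced map to the normalization of $T$ is given by a $G$-stable two-dimensional space $U$ of forms. An element of $G$ acts trivially on $T$ only if it is scalar on $W'$. So the image of $G$ in $\PGL(U)$ is polyhedral. Lift two generators of a Klein four-subgroup of this image to $G$. Their commutator acts on $U$ by $-1$, so it has even order. But it acts on the faithful module $W'$ by a scalar of determinant one, so its order divides $3$. This is a contradiction.

Suppose now that $W=\langle p,q\rangle\oplus\C t$ and $W'=\langle p',q'\rangle\oplus\C t'$. Assume that the semi-invariant derivation $D'=\partial/\partial t'$ does not vanish on $\C[p,q]$. Form its leading part $\hat D$ as in \S\ref{sec:curves}. It is a semi-invariant bihomogeneous locally nilpotent derivation of $\C[p,q,t]$, of degree $e\ge0$ in $t$. Then $t$ divides $\hat D(t)$, so $\hat D(t)=0$. Hence $\hat D=t^eD_0$, where $D_0$ is a nonzero homogeneous locally nilpotent derivation of $\C[p,q]$. The kernel of $D_0$ is generated by one linear form and is $G$-stable, contrary to irreducibility.

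By symmetry we conclude that $\C[p,q]=\C[p',q']$. By irreducibility, the leading forms of $p'$ and $q'$ have the same degree and are not proportional. So they are algebraically independent, and this degree is one. Hence $\langle p',q'\rangle=\langle p,q\rangle$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
We may assume that $k$ is finitely generated over $\Q$, and embed it in $\C$. By Theorem \ref{th:main}, $\cO(V_\C)$ has a frame. The group $\Aut(\C/k)$ permutes the frames, and a subspace stable under this group is defined over $k$. If a frame is irreducible, it is defined over $k$ by Proposition \ref{prop:unique}.

Otherwise let $\langle p,q\rangle\oplus\C t$ be a frame. By the same proposition, the spaces $\langle p,q\rangle$ and $\C[p,q]\oplus\C t$ do not depend on its choice, so they are defined over $k$. Averaging over $G$, we find in the second space a $G$-stable line defined over $k$ and complementary to $\C[p,q]$. This gives a frame defined over $k$.
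\end{proof}

\subsection{Examples}

\subsubsection{From a reducible boundary to an irreducible one}
Let $\mathfrak A_4$ act on $\A^3$ by cyclic permutations and even sign changes of the coordinates. The completion $Y=(\PP^1)^3$ has invariant Picard number one, and its three boundary components meet in a point. The construction of Section \ref{sec:completion} blows up this point, flops the three double curves of the boundary, and contracts the three original boundary components. It ends with $\PP^3$ and the plane at infinity.

\subsubsection{The two quadric cases}
Let $G\subset\SO_3$ be polyhedral and let $f=x^2+y^2+z^2$. The generic fiber of $f$ is an affine quadric as in Lemma \ref{lem:generic}. The graph of $f$ identifies $\A^3$ with the complement of the tangent hyperplane section $\{t=0\}$ in the quadric $\{x^2+y^2+z^2=wt\}\subset\PP^4$. This is an equivariant Fano completion as in case (ii) of Lemma \ref{lem:equation}, with $\varepsilon=0$. So neither the integer $r$ nor the completion in Theorem \ref{th:completion} is determined by the action.

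\subsubsection{Groups that are not large}
The derivation $z\,\partial_y-2y\,\partial_x$ has kernel $\C[z,xz+y^2]$ and plinth ideal $(z)$. This kernel is preserved by all the matrices $\mathrm{diag}(\lambda,\mu,\nu)$ with $\lambda\nu=\mu^2$. So finite abelian groups of arbitrarily large order preserve an $\A^1$-fibration which is not a coordinate projection. Theorem \ref{th:completion} still applies to such groups, but the rigidity used in Section \ref{sec:fibrations} does not hold for them.

\end{document}
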